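\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\keywords{Plane curves, Legendrian curves, Higgs sheaves, Bogomolov inequality, Tangencies, Szemer\'edi--Trotter theorem}
\subjclass[2020]{14H50, 14J60, 14N20, 52C10}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\mP}{\mathbb{P}}
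\newcommand{\mR}{\mathbb{R}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\chit}{\chi_{\mathrm{top}}}
\numberwithin{equation}{section}

\title[Higgs sheaves and Szemer\'edi--Trotter inequality]{Higgs sheaves and Szemer\'edi--Trotter inequality for plane curves of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a reduced complex plane curve of degree $d$ and class $d^*$, with arbitrary singularities. We show that the first Betti number of its conormal curve, and more generally of any Legendrian curve of bidegree $(d,d^*)$, is $O((dd^*)^{2/3}+d+d^*)$ with an absolute constant. For a configuration of points and lines this is the Szemer\'edi--Trotter theorem. We deduce that $n$ irreducible curves of degree at most $e$ have $O(e^2n^{4/3})$ tangencies, which is optimal both in $n$ and in $e$. In particular we prove the discrete circle tangency conjecture. Finally we bound the genus and the number of cusps of an irreducible curve in terms of its degree and class.
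\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\mP^2$ be a reduced complex plane curve, possibly reducible. We denote by $d$ its degree and by $d^*$ its \emph{class}, that is the sum of the degrees of the duals of its components, where a line counts zero. For a point $p$ we write $m_p$ for the multiplicity of $C$ at $p$ and $t_p$ for the number of distinct lines in the tangent cone. Our main object is the integer
\begin{equation}
T(C)=\sum_{p}(m_p-t_p).
\end{equation}
Ordinary multiple points give no contribution to $T(C)$, while each cusp and each tacnode gives $1$.

If $C$ is a union of many smooth curves, to bound $T(C)$ is to bound the number of their tangencies. For $n$ circles in $\mR^2$ this is the \emph{circle tangency problem}, which Wolff proposed in \cite{Wo} as a discrete model for the Kakeya problem for circles. There are configurations with about $n^{4/3}$ points of tangency, see \cite{Sc}, and the conjecture is that the number of these points is always $O(n^{4/3})$; see \cite[Section 1]{MO}.

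Wolff obtained the exponent $3/2+\varepsilon$. Ellenberg, Solymosi and Zahl proved in \cite{ESZ} the bound $O(n^{3/2})$ for $n$ algebraic curves of degree at most $e$, with a constant depending on $e$. For well-spaced circles Maldague and Ortiz reached $25/18+\varepsilon$ in \cite{MO}. The recent preprint \cite{Cut} improves the related estimates on cutting real circles and parabolas into pseudo-segments. In particular it lowers the exponent for the incidences between $n$ points and $n$ circles from the value $15/11$ of \cite{AS} to essentially $61/45$.

In this paper we solve the problem for curves of any degree, and we do not ask the degree to be bounded. The natural setting is the flag variety $\mF\subset\mP^2\times\check\mP^2$, given by $\sum\xi_ix_i=0$, with its contact form $\sum\xi_idx_i=-\sum x_id\xi_i$. Recall that a reduced projective curve $\Lambda\subset\mF$ is \emph{Legendrian} if this form vanishes on it. Its \emph{bidegree} $(d,d^*)$ is the pair of its degrees with respect to the hyperplane classes of the two factors. The flags tangent to $C$ form a Legendrian curve $\Lambda_C$, the \emph{conormal curve}, whose bidegree is given by the degree and the class of $C$. We prove:

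\begin{thml}\label{A}
There is an absolute constant $c$ such that every Legendrian curve $\Lambda\subset\mF$ of bidegree $(d,d^*)$ has first Betti number
$$
b_1(\Lambda)\leq c\,\big((dd^*)^{2/3}+d+d^*\big).
$$
The same bound holds for $T(C)$, for every reduced plane curve $C$ of degree $d$ and class $d^*$.
\end{thml}

A set of $d$ lines and $d^*$ points gives a Legendrian curve with $d+d^*$ smooth rational components and one node for each incidence. In this case Theorem \ref{A} is the theorem of Szemer\'edi and Trotter \cite{ST}, proved over $\mC$ by T\'oth \cite{To} and Zahl \cite{Za}; algebraic proofs have recently been found in \cite{Le} and \cite{MX}. In particular the term $(dd^*)^{2/3}$ cannot be lowered. Thus the Szemer\'edi--Trotter inequality holds for all plane curves, with the degree in place of the number of lines and the class in place of the number of points.

To state the application to tangencies we follow \cite{ESZ}. Given a finite set of irreducible curves and a flag $\zeta=(p,l)$, call $\mathrm{mult}(\zeta)$ the number of curves which are smooth at $p$ with tangent line $l$. The \emph{number of tangencies} is the sum of $\mathrm{mult}(\zeta)$ over the flags with $\mathrm{mult}(\zeta)\geq2$.

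\begin{thml}\label{B}
There is an absolute constant $c$ such that $n$ distinct irreducible complex plane curves of degree at most $e$ have at most $c\,e^2n^{4/3}$ tangencies. Up to the value of $c$, this is optimal for all $n\geq4$ and $e\geq2$.
\end{thml}

The complexification of a circle is a smooth conic, hence the case $e=2$ gives the conjecture recalled above.

\begin{cor}
Given $n$ circles in $\mR^2$, there are $O(n^{4/3})$ points where two of them are tangent.
\end{cor}

Both theorems come from one inequality, which also takes into account the ordinary points of high multiplicity. For a positive integer $s$ set
$$
T_s(C)=\sum_p\big(m_p-\min(t_p,s)\big)=T(C)+\sum_p(t_p-s)^+ .
$$

\begin{thml}\label{C}
Let $C$ be a reduced complex plane curve of degree $d$ and class $d^*$. For every positive integer $k$ with $k^3\leq d$ we have
$$
T_{4k}(C)\leq 11000\,\frac{d^2}{k^2}+150\,k\,d^*.
$$
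\end{thml}

We have not tried to optimize the constants. The proof uses the Bogomolov inequality for Higgs bundles, due to Simpson \cite{Si}. We start from the bundle $\bigoplus_{j=0}^kS^j\Omega^1_{\mP^2}$, with the Higgs field given by contraction. On a suitable covering we enlarge its top summand by the sections $\omega^k/h$, where $\omega$ is conormal to a sheet of $C$ and $h$ is a twelfth root of the equation of that sheet. These sections become dependent where two sheets are tangent, or where many sheets meet, and this increases the second Chern character. On the other hand the new sheaf has rank about $k^2/2$, and its slopes are $O(d/k^2)$ unless a large part of $C$ solves a first order differential equation of low degree. Such a part can be treated directly.

The use of Chern class inequalities on coverings branched along a plane curve goes back to Hirzebruch \cite{Hi}; see \cite{La} for arbitrary singularities and \cite{Pa}, \cite{BP} for the approach by parabolic bundles. For $k=1$ our Higgs bundle is the one by which Simpson recovers the Miyaoka--Yau inequality, and its enlargement is of the kind introduced by Miyaoka in \cite{Mi}. Here it is essential to let $k$ grow with the curve. The treatment of the solutions of a differential equation refines the argument of \cite{ESZ}, and the device of discarding the curves which lie on surfaces of low degree is taken from Guth and Katz \cite{GK}.

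In Section \ref{sez1} we collect what we need on conormal curves and on differential equations. The Higgs sheaf is constructed in Section \ref{sez2}. We estimate its second Chern character in Section \ref{sez3} and its slopes in Section \ref{sez4}. Theorems \ref{C} and \ref{A} are proved in Section \ref{sez5}. Finally Section \ref{sez6} contains the proof of Theorem \ref{B} and the applications to incidences and to cusps.

\section{Conormal curves and first order differential equations}
\label{sez1}

We work over $\mC$ and we write $\Omega=\Omega^1_{\mP^2}$. Let $C$ be a reduced plane curve of degree $d$ and class $d^*$, with normalization $\nu\colon\widetilde C\to C$. The points of $\widetilde C$ are the \emph{branches} of $C$.

\subsection{The Euler characteristic of the conormal curve}
Each branch $\beta$ has a center, a tangent line and a multiplicity $q_\beta\geq1$. Center and tangent line define a morphism $\widetilde C\to\mF$ whose image is $\Lambda_C$. For a flag $\zeta$ we call $\mu(\zeta)$ the sum of the $q_\beta$ over the branches which map to $\zeta$, so that
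\begin{equation}\label{flags}
T(C)=\sum_{\zeta\in\mF}(\mu(\zeta)-1)^+ .
\end{equation}
We denote by $\sL\subset\nu^*\Omega$ the kernel of $\nu^*\Omega\to\Omega^1_{\widetilde C}$. It is a line subbundle.

\begin{lem}\label{euler}
We have $\deg\sL=-(d+d^*)$ and $\chit(\Lambda_C)=2d-d^*-T(C)$.
\end{lem}
\begin{proof}
By the Euler sequence $\sL(1)\subset\nu^*\Omega(1)\subset\sO_{\widetilde C}^3$ is spanned by the equation of the tangent line, hence it has degree $-d^*$.

The Hurwitz formula for the projection from a general point gives $\chit(\widetilde C)=2d-d^*-\sum_\beta(q_\beta-1)$. As a topological space, $\Lambda_C$ is obtained from $\widetilde C$ by identifying the branches over the same flag. The second formula now follows from (\ref{flags}).
\end{proof}

\begin{rmk}\label{structure}
An irreducible Legendrian curve is either a fiber of $\mF\to\mP^2$ or the conormal curve of its image. Hence every Legendrian curve is the union of some $\Lambda_C$ and of the fibers over a finite set $P\subset\mP^2$, and its bidegree is $(d,d^*+|P|)$. The exchange of the two factors of $\mP^2\times\check\mP^2$ preserves the Legendrian condition.
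\end{rmk}

\subsection{Solutions of a differential equation}
From now on we fix affine coordinates $x,y$ which are \emph{adapted} to $C$, in the following sense. The line at infinity contains no singular point of $C$, and the common point $o$ of the vertical lines lies neither on $C$ nor on a line tangent to $C$ at a singular point. General coordinates are adapted to $C$, and then also to every union of components of $C$.

The slope $z=dy/dx$ is a rational function on each component of $\widetilde C$.

\begin{defn}
A nonzero polynomial $g\in\mC[x,y,z]$ has \emph{type} $(a,b)$ if it has total degree $a$ in $x,y$ and degree $b$ in $z$. A component of $C$ \emph{satisfies} $g$ if $g(x,y,dy/dx)$ vanishes identically on it.
\end{defn}

The type is additive under products. The function $z$ is a ratio of two coordinates of the tangent line, so it has at most $d^*$ poles. Therefore, if $g$ has type $(a,b)$ and no component of $C$ satisfies $g$, then
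\begin{equation}\label{zeros}
g(x,y,z)\text{ has at most } ad+bd^*\text{ zeros on }\widetilde C,
\end{equation}
counted with multiplicity. The next lemma extends an argument of \cite{ESZ} to singular branches.

\begin{lem}\label{solutions}
Let $g$ be of type $(a,b)$. If every component of $C$ satisfies $g$ and none satisfies $g_z=\partial g/\partial z$, then $T(C)\leq ad+bd^*$.
\end{lem}
\begin{proof}
Consider on $\mC^3$ the vector field
$$
\xi=g_z(\partial_x+z\partial_y)-(g_x+zg_y)\partial_z .
$$
On $\widetilde C$ we have $dy=z\,dx$ and $(g_x+zg_y)dx+g_zdz=0$. Hence along any branch $t\mapsto(x(t),y(t),z(t))$ we can write $\xi=f(t)\,d/dt$ with $f$ meromorphic and nonzero, and $g_z=f\,x'$.

Let $\zeta$ be a flag with $\mu(\zeta)\geq2$. It lies over a singular point of $C$, so it is a point $(x_0,y_0,z_0)$ of $\mC^3$, and $x'$ has order $q_\beta-1$ at every branch $\beta$ over $\zeta$.

If $\xi(\zeta)\neq0$, there is a unique germ of integral curve through $\zeta$ and it is smooth. Then there is only one branch over $\zeta$, we have $f(0)\neq0$, and $g_z$ has order $\mu(\zeta)-1$ on it.

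If $\xi(\zeta)=0$, take a branch $\beta$ over $\zeta$, and let $u$ be a function of least order on $\beta$ among $x-x_0$, $y-y_0$, $z-z_0$. The polynomial $\xi(u)$ vanishes at $\zeta$, so $\ord(fu')\geq\ord(u)$ and $f(0)=0$. Hence $g_z$ has order at least $q_\beta$ on $\beta$.

In both cases $g_z$ has at least $\mu(\zeta)-1$ zeros over $\zeta$. We conclude by (\ref{flags}) and (\ref{zeros}).
\end{proof}

\subsection{Subspaces of symmetric differentials}
The vector fields $\partial_x,\partial_y$ are regular on $\mP^2$. They give an injection $\Omega\subset\sO\,dx\oplus\sO\,dy$, and hence injections $S^j\Omega\subset\sO_{\mP^2}^{j+1}$ which are isomorphisms on $\mC^2$. Put $K=\mC(x,y)$.

\begin{defn}\label{belong}
Let $V$ be a $K$-subspace of the generic fiber of $S^j\Omega$. We denote by $\sS(V)$ the saturated subsheaf of $\sO^{j+1}_{\mP^2}$ with generic fiber $V$, and we put $\delta(V)=-\deg\sS(V)\geq0$. A component of $C$ \emph{belongs} to $V$ if, at its general point, $(dy-z\,dx)^j$ lies in the fiber of $\sS(V)$.
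\end{defn}

Note that $\sS(V)$ is a subbundle outside a finite set.

\begin{lem}\label{base}
Assume that $r=\dim_KV\leq j$. There is a polynomial $g$ of type $(a,b)$, without nonconstant factors in $\mC[x,y]$, such that
$$
a\leq\frac{\delta(V)}{j+1-r},\qquad b\leq r,
$$
and such that the components of $C$ which belong to $V$ and do not satisfy $g$ have total degree at most $2j\,\delta(V)$.
\end{lem}
\begin{proof}
We identify a linear form $Q$ on the fiber of $\sO^{j+1}$ with the polynomial $\langle Q,(dy-z\,dx)^j\rangle$, of degree at most $j$ in $z$. Let $\sA$ be the annihilator of $\sS(V)$. It is a saturated subsheaf of the dual trivial bundle, of rank $j+1-r$ and degree $-\delta(V)$. The module $A=H^0(\mC^2,\sA)$ is contained in $\mC[x,y,z]$, and a component which belongs to $V$ satisfies every element of $A$.

Let $g$ be the greatest common divisor of the elements of $A$. Since $\sA$ is saturated, $g$ has no nonconstant factor in $\mC[x,y]$. The space $A\otimes K$ has dimension $j+1-r$ and it consists of multiples of $g$ of degree at most $j$ in $z$. This gives $b\leq r$. The common zero set $\Sigma\subset\mC^3$ of the elements of $g^{-1}A$ has dimension at most one.

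Take a general line $L$, with affine coordinate $u$. Along $L$ the sheaf $\sA$ is a subbundle, so
$$
\sA|_L=\bigoplus_{i=1}^{j+1-r}\sO_L(-a_i),\qquad a_i\geq0,\qquad\sum_i a_i=\delta(V).
$$
The summands give polynomials $Q_i(u,z)$, with $\deg_uQ_i\leq a_i$ and $\deg_zQ_i\leq j$, which form a basis of the $\mC[u]$-module of the restrictions of the elements of $A$. In particular $Q_i=g|_L\cdot Q_i'$. Since $\deg_u g|_L=a$, we get $a\leq a_i$ for all $i$, and the bound on $a$ follows.

The common zeros of the $Q_i'$ are the points of $\Sigma$ over $L$, and these are finite in number. So two general linear combinations of the $Q'_i$ are coprime, and by B\'ezout's theorem on $\mP^1\times\mP^1$ there are at most $2j\,\delta(V)$ common zeros. The components which belong to $V$ and do not satisfy $g$ meet $L$ in as many distinct points as their total degree, and over each of these points there is a common zero.
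\end{proof}

\section{A Higgs sheaf associated to a plane curve}
\label{sez2}

In this section and in the next two we fix $C$ and an integer $k\geq1$.

\subsection{Splitting the curve by base change}
Let $X_0\to\mP^1$ be the ruled surface obtained by blowing up $\mP^2$ at $o$. Choose a Galois covering $B\to\mP^1$, with $B$ smooth and connected, such that the equation of $C$ splits over $\mC(B)$ as a polynomial in $y$. Put $X=X_0\times_{\mP^1}B$ and call $\rho\colon X\to\mP^2$ the natural map. The surface $X$ is smooth and ruled over $B$, and
$$
\rho^*C=S_1+\dots+S_d
$$
where the $S_i$ are distinct sections. They do not meet the section $\rho^{-1}(o)$, which has negative self-intersection, hence $S_i^2>0$.

Let $\sL_i\subset\rho^*\Omega|_{S_i}$ be the kernel of the map to $\Omega^1_{S_i}$. It is the pullback of $\sL$. The map $\bigsqcup_i S_i\to\widetilde C$ has degree $\deg\rho$ over each component, so Lemma \ref{euler} gives
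\begin{equation}\label{degL}
\sum_i\deg\sL_i=-(d+d^*)\deg\rho .
\end{equation}

\begin{lem}\label{cover}
There are a smooth projective surface $Y$ and a generically finite surjective morphism $\tau\colon Y\to X$ with the following properties.
\begin{enumerate}[{\rm i)}]
\item For every $i$ we have $\tau^*S_i=12D_i$, with $D_i$ an effective divisor.
\item The map $\sigma=\rho\circ\tau$ factors through the blow-up of $\mP^2$ at the singular points of $C$.
\item The extension $\mC(Y)/K$ is Galois, and its group $\Gamma$ acts compatibly on $Y$ and on $X$, permuting the $D_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a finite open cover of $X$ on which all the $S_i$ are principal. Adjoin to $\mC(X)$ a twelfth root of each local equation, and take the Galois closure over $K$. Blow up $X_0$ at the singular points of $C$, normalize it in this field, and let $Y$ be the minimal resolution of the result. Since $X$ is the normalization of $X_0$ in the Galois subextension $\mC(X)$, the map $Y\to X_0$ lifts to an equivariant morphism $\tau$. The three properties are now clear.
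\end{proof}

We set $H=\sigma^*\sO_{\mP^2}(1)$ and $M=H^2=\deg\sigma$.

\subsection{$\sG$ or the sheaf of symmetric differentials with fractional poles}
Locally on $X$ we choose a section $\omega_i$ of $\rho^*\Omega$ whose restriction to $S_i$ generates $\sL_i$, and we use the same letter for the induced section of $\sigma^*\Omega$. Let $h_i$ be a local equation of $D_i$.

\begin{defn}
For $0\leq i\leq d$ we define the following sheaf of rational sections of $\sigma^*S^k\Omega$:
$$
\sG_i=\sigma^*S^k\Omega+\sum_{l\leq i}\sO_Y\cdot\frac{\omega_l^k}{h_l}.
$$
We put $\sG=\sG_d$ and
$$
\sE=\sG\oplus\bigoplus_{j=0}^{k-1}\sigma^*S^j\Omega .
$$
\end{defn}

The section $\omega_i$ is unique up to a unit and up to multiples of $h_i^{12}$. Hence the $\sG_i$ do not depend on the choices. They are coherent and torsion free, and $\sG$ is $\Gamma$-invariant. Note that
\begin{equation}\label{rank}
\rank\sE=\binom{k+2}{2}\leq3k^2 .
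\end{equation}

\subsection{The Higgs field}
Recall that a \emph{Higgs sheaf} on $Y$ is a torsion free coherent sheaf $\sF$ with an $\sO_Y$-linear map $\theta\colon\sF\to\sF\otimes\Omega^1_Y$ such that $\theta\wedge\theta=0$. A \emph{Higgs subsheaf} is a $\theta$-invariant subsheaf.

Contraction with vector fields gives maps $S^j\Omega\to S^{j-1}\Omega\otimes\Omega$, which send $\omega^j$ to $j\,\omega^{j-1}\otimes\omega$. We pull them back to $Y$ and we compose with $\sigma^*\Omega\to\Omega^1_Y$ on the last factor. Contractions commute, so we obtain a Higgs field $\theta$ on $\sE_0=\bigoplus_{j=0}^k\sigma^*S^j\Omega$.

\begin{lem}
The field $\theta$ extends to a Higgs field on $\sE$.
\end{lem}
\begin{proof}
Let $s_i$ be a local equation of the smooth curve $S_i$. The image of $\omega_i$ in $\Omega^1_X$ vanishes as a form on $S_i$, so it lies in $\sO_X\,ds_i+s_i\Omega^1_X$. Since $\tau^*s_i$ is a unit times $h_i^{12}$, the image $\eta_i$ of $\omega_i$ in $\Omega^1_Y$ is divisible by $h_i^{11}$. Hence
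$$
\theta(\omega_i^k/h_i)=k\,\omega_i^{k-1}\otimes(\eta_i/h_i)
$$
is a regular section of $\sigma^*S^{k-1}\Omega\otimes\Omega^1_Y$.
\end{proof}

\section{Relation between $\ch_2(\sE)$ and the singular points}
\label{sez3}

\subsection{The divisors $Z_i$}
We regard $\sL_i$ as a line bundle on $B\cong S_i$, and we call $L_i$ the class of its pullback to $Y$. By construction $\sG_i/\sG_{i-1}$ is a quotient of $\sO_{D_i}(kL_i+D_i)$. Therefore
$$
\sG_i/\sG_{i-1}\cong\sO_{W_i}(kL_i+D_i)
$$
for a closed subscheme $W_i\subset D_i$.

\begin{defn}
We call $Z_i$ the effective divisor such that $D_i-Z_i$ is the divisorial part of $W_i$.
\end{defn}

At the generic point of a component of $D_i$ which dominates $S_i$ we have $\sG_{i-1}=\sG_0$, and $\omega_i^k$ is part of a basis of $\sG_0$. So $W_i=D_i$ at this point. It follows that $Z_i$ is contracted by $\tau$, and in particular $D_i\cdot Z_i=L_i\cdot Z_i=0$.

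\begin{lem}\label{chern}
We have
$$
2\,\ch_2(\sE)\geq-\frac{k}{6}(d+d^*)M-\sum_iZ_i^2 .
$$
\end{lem}
\begin{proof}
By the Euler sequence, $S^k(\sO_{\mP^2}(-1)^3)$ has a filtration with quotients $S^j\Omega$, $0\leq j\leq k$. Hence $2\,\ch_2(\sE_0)=\binom{k+2}{2}k^2M\geq0$.

The ideal of $W_i$ is the product of $\sO_Y(Z_i-D_i)$ and of an ideal of finite colength $l_i\geq0$. So
\begin{align*}
2\,\ch_2(\sG_i/\sG_{i-1})&=2(kL_i+D_i)\cdot(D_i-Z_i)-(D_i-Z_i)^2+2l_i\\
&=2k\,L_i\cdot D_i+D_i^2-Z_i^2+2l_i .
\end{align*}
Now $D_i^2>0$ because $S_i^2>0$, and $\sum_iL_i\cdot D_i=-(d+d^*)M/12$ by (\ref{degL}). We conclude by summing over $i$.
\end{proof}

\subsection{The local computation}
Let $p$ be a singular point of $C$, which we translate to the origin, and let $E_p$ be the exceptional curve over $p$ in the blow-up of Lemma \ref{cover}. Fix a point $\tilde p\in\rho^{-1}(p)$ and let $I$ be the set of the indices $i$ such that $\tilde p\in S_i$.

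For $i\in I$ the section $S_i$ has equation $y=\phi_i$, and the $\phi_i$ are the Puiseux expansions of $C$ at $p$. No tangent line at $p$ is vertical. Hence a branch of multiplicity $q$ and slope $\lambda$ gives $q$ expansions, which are power series in $x^{1/q}$ of the form $\lambda x+o(x)$. In particular $|I|=m_p$, and $I$ is the disjoint union of $t_p$ subsets $I_\lambda$, one for each slope. For $i\in I$ we can take
$$
\omega_i=dy-\phi_i'\,dx,\qquad \phi_i'=d\phi_i/dx .
$$

Let $E\subset\tau^{-1}(\tilde p)$ be an irreducible curve which dominates $E_p$, with ramification index $\epsilon_E$. Normalize its valuation as $v=\ord_E/\epsilon_E$. Then $v(x)=1$, and $y/x$ restricts to a nonconstant function on $E$. It follows that $v(y-\phi_i)=1$ and $v(h_i)=1/12$ for $i\in I$. We write the coefficient of $E$ in $Z_i$ as
$$
\frac{\epsilon_E}{12}\,w_i(E),\qquad 0\leq w_i(E)\leq1 .
$$

\begin{lem}\label{local}
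We have
$$
\sum_{i\in I}w_i(E)\geq m_p-k-1\qquad\text{and}\qquad\sum_{i\in I_\lambda}w_i(E)\geq\left\lfloor\frac{|I_\lambda|}{2}\right\rfloor\quad\text{for every }\lambda.
$$
\end{lem}
\begin{proof}
We localize at the generic point of $E$ and we measure lengths in units of $\epsilon_E/12$. Then $\sG_i/\sG_{i-1}$ has length $1-w_i(E)$ for $i\in I$. For $J\subset I$ let $\sG(J)$ be the module generated by $\sG_0$ and by the $\omega_i^k/h_i$ with $i\in J$. If $i\in J$, then $\sG_i/\sG_{i-1}$ is a quotient of $\sG(J\cap[1,i])/\sG(J\cap[1,i-1])$. Hence
\begin{equation}\label{length}
\sum_{i\in J}(1-w_i(E))\leq\mathrm{length}\,\big(\sG(J)/\sG_0\big).
\end{equation}

The module $\sG_0$ is free of rank $k+1$, and all the generators of $\sG(I)$ have coefficients of valuation at least $-1/12$. So for $J=I$ the right hand side of (\ref{length}) is at most $k+1$. This is the first inequality.

Now take $J=I_\lambda$ and put $\mu=|I_\lambda|$. The branches of slope $\lambda$ have multiplicity at most $\mu$, hence $v(\phi_i'-\lambda)\geq1/\mu$ for $i\in J$. We expand
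$$
\frac{\omega_i^k}{h_i}=\sum_{j=0}^k\binom kj\frac{(\lambda-\phi_i')^j}{h_i}\,dx^j\,(dy-\lambda\,dx)^{k-j}.
$$
The elements $dx^j(dy-\lambda\,dx)^{k-j}$ are a basis of $\sG_0$ which does not depend on $i\in J$. The $j$-th coefficient has valuation at least $j/\mu-1/12$, so it is regular when $j\geq\mu/2$. There are at most $\lceil\mu/2\rceil$ other values of $j$. Hence the right hand side of (\ref{length}) is at most $\lceil\mu/2\rceil$, and the second inequality follows.
\end{proof}

\begin{prop}\label{gain}
We have $-\sum_iZ_i^2\geq M\,T_{3k}(C)/864$.
\end{prop}
\begin{proof}
The pullback of $E_p$ to $Y$ is a sum of divisors $F_{\tilde p}$ with disjoint supports $\tau^{-1}(\tilde p)$, one for each $\tilde p\in\rho^{-1}(p)$. Let $E\subset\tau^{-1}(\tilde p)$ be an irreducible curve. By the projection formula $E\cdot F_{\tilde p}=-n_E$, where $n_E$ is the degree of $E\to E_p$, which is zero if $E$ does not dominate $E_p$. Hence
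$$
M_{\tilde p}:=-F_{\tilde p}^2=\sum_E\epsilon_En_E,\qquad\sum_{\tilde p\in\rho^{-1}(p)}M_{\tilde p}=M,
$$
where the first sum is over the curves $E\subset\tau^{-1}(\tilde p)$ which dominate $E_p$. In the same way, for $i\in I$,
$$
-Z_i\cdot F_{\tilde p}=\frac{M_{\tilde p}}{12}\,w_i(\tilde p),\qquad\text{where}\quad w_i(\tilde p)=\frac1{M_{\tilde p}}\sum_E\epsilon_En_E\,w_i(E).
$$

By the Hodge index theorem the intersection form is negative definite on $H^\perp$. This space contains the $Z_i$ and the $F_{\tilde p}$, and the latter are nonzero and mutually orthogonal. Bessel's inequality for each $Z_i$ gives
\begin{equation}\label{bessel}
-\sum_iZ_i^2\geq\frac1{144}\sum_{\tilde p}M_{\tilde p}\sum_{i\in I}w_i(\tilde p)^2,
\end{equation}
where $\tilde p$ runs over the preimages of all the singular points and $I$ depends on $\tilde p$.

The numbers $w_i(\tilde p)$ are averages of the $w_i(E)$ with weights independent of $i$, so they satisfy the inequalities of Lemma \ref{local}. Since $\lfloor\mu/2\rfloor^2/\mu\geq(\mu-1)/6$ for every integer $\mu\geq1$, the Cauchy--Schwarz inequality on each $I_\lambda$ gives
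$$
\sum_{i\in I}w_i(\tilde p)^2\geq\frac{m_p-t_p}{6}.
$$
If $m_p>3k$, then $m_p-k-1\geq m_p/2$, and the Cauchy--Schwarz inequality on $I$ shows that the same sum is at least $m_p/4$. In all cases it is at least $(m_p-\min(t_p,3k))/6$. We substitute this in (\ref{bessel}).
\end{proof}

\section{Slopes of $\sE$ and the Bogomolov inequality}
\label{sez4}

For a coherent sheaf $\sF$ on $Y$ we put $\deg\sF=c_1(\sF)\cdot H/M$. With this normalization the degree of a vector bundle on $\mP^2$ is preserved by $\sigma^*$.

\subsection{Higgs sheaves with bounded slopes}
We first recall Simpson's result, see \cite[Theorem 1 and Proposition 3.4]{Si}.

\begin{thm}\label{simpson}
Let $(\sF,\theta)$ be a locally free Higgs sheaf on a smooth complex projective surface. If it is slope stable with respect to an ample class, then $2\,\ch_2(\sF)\leq c_1(\sF)^2/\rank\sF$.
\end{thm}

Our sheaf need not be stable and $H$ is only nef and big, so we use the following consequence.

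\begin{cor}\label{bogomolov}
Let $\gamma\geq0$. Assume that $\deg\sF\leq\gamma\,\rank\sF$ for every Higgs subsheaf $\sF\subset\sE$ and that $\deg\sQ\geq-\gamma\,\rank\sQ$ for every torsion free quotient $\sQ$ of $\sE$. Then $2\,\ch_2(\sE)\leq\gamma^2M\,\rank\sE$.
\end{cor}
\begin{proof}
Fix an ample class $A$ and put $H_\varepsilon=H+\varepsilon A$, with $\varepsilon>0$ rational. There is a constant $\gamma'\geq0$ such that the subsheaves of $\sE$ have $A$-slope at most $\gamma'$ and its torsion free quotients have $A$-slope at least $-\gamma'$.

Refine the Harder--Narasimhan filtration of the Higgs sheaf $\sE$ with respect to $H_\varepsilon$ to a filtration whose quotients $\sQ_l$ are torsion free and stable. Their $H_\varepsilon$-slopes are non-increasing. The first of them is a subsheaf of $\sE$ and the last is a quotient, so all these slopes have absolute value at most $\gamma M+\varepsilon\gamma'$.

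The double dual of $\sQ_l$ is a stable locally free Higgs sheaf with the same $c_1$, and $\ch_2(\sQ_l)\leq\ch_2(\sQ_l^{\vee\vee})$. By Theorem \ref{simpson} and the Hodge index theorem,
$$
2\,\ch_2(\sQ_l)\leq\frac{(c_1(\sQ_l)\cdot H_\varepsilon)^2}{H_\varepsilon^2\,\rank\sQ_l}\leq\frac{(\gamma M+\varepsilon\gamma')^2}{H_\varepsilon^2}\,\rank\sQ_l .
$$
We sum over $l$ and we let $\varepsilon$ tend to zero.
\end{proof}

\subsection{The notion of spread curve}
Let $N$ be an integer such that $N\geq d$ and $N\geq k^3$.

\begin{defn}\label{spread}
We say that $C$ is \emph{$(k,N)$-spread} if, for every irreducible polynomial $g$ of type $(a,b)$ with $b\geq1$, the components of $C$ which satisfy $g$ have total degree at most $ak^2+bN/k$.
\end{defn}

By additivity of the type, the same bound then holds for every $g$ without nonconstant factors in $\mC[x,y]$.

\begin{prop}\label{slope}
If $C$ is $(k,N)$-spread, every Higgs subsheaf $\sF\subset\sE$ satisfies $\deg\sF\leq(N/k^2)\,\rank\sF$.
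\end{prop}
\begin{proof}
Since $H$ is nef, among the nonzero Higgs subsheaves of maximal slope there is a unique one which is saturated and has maximal rank. It is enough to prove the statement for this subsheaf $\sF$. By uniqueness it is $\Gamma$-invariant, so its generic fiber is defined over $K$.

Let $\sF_j$ be the projection to the summand of degree $j$ of the subsheaf of $\sF$ formed by the sections with no component of degree greater than $j$. The generic fiber of $\sF_j$ comes from a $K$-subspace $V_j$ of the generic fiber of $S^j\Omega$. Put $r_j=\dim V_j$ and $\delta_j=\delta(V_j)$. We have $\rank\sF=\sum r_j$ and $\deg\sF=\sum\deg\sF_j$.

Let $C'$ be the union of the components of $C$ which belong to $V_k$, and let $d'$ be its degree. Since $\sF$ is a Higgs subsheaf, contraction with $\partial_y$ sends $V_j$ to $V_{j-1}$, hence $\sS(V_j)$ to $\sS(V_{j-1})$. It sends $(dy-z\,dx)^j$ to $j(dy-z\,dx)^{j-1}$. Therefore the components of $C'$ belong to $V_j$ for every $j$.

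We claim that
\begin{equation}\label{degF}
\deg\sF\leq\frac{d'}{12}-\sum_{j=0}^k\delta_j .
\end{equation}
Outside the preimage of a finite set, $\sF_j\cap\sigma^*S^j\Omega$ is a subsheaf of $\sigma^*\sS(V_j)$ of the same rank. The curves contracted by $\sigma$ do not affect the degree, so $\deg(\sF_j\cap\sigma^*S^j\Omega)\leq-\delta_j$. For $j<k$ this intersection is $\sF_j$.

It remains to consider $\sF_k/(\sF_k\cap\sG_0)\subset\sG/\sG_0$ along an irreducible curve $E\subset Y$ which dominates a component of $C$. Such a curve lies in exactly one $D_i$, and at its generic point $\sG/\sG_0\cong\sO_Y/(h_i)$. Suppose that there $\sF_k$ contains an element $s+f\omega_i^k$ with $s\in\sG_0$ and $f$ not regular. Dividing by $f$ and restricting to $E$, we see that $\omega_i^k$ lies in the fiber of $\sigma^*\sS(V_k)$, that is $\sigma(E)\subset C'$. Since $12\sum D_i=\sigma^*C$, the degree of $\sF_k/(\sF_k\cap\sG_0)$ is at most $d'/12$. This proves (\ref{degF}).

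Next we show that
\begin{equation}\label{dprime}
d'\leq6k\,\delta_j+4r_jN/k\qquad\text{for } k/2\leq j\leq k.
\end{equation}
If $r_j>k/4$ this holds because $d'\leq N$. If $r_j\leq k/4$, then $j+1-r_j>k/4$. Lemma \ref{base} applied to $V_j$ gives a polynomial $g$ of type $(a,b)$ with $a\leq4\delta_j/k$ and $b\leq r_j$. The components of $C'$ which do not satisfy $g$ have total degree at most $2k\delta_j$. Since $C$ is spread, those which satisfy $g$ have total degree at most $4k\delta_j+r_jN/k$. So (\ref{dprime}) holds in this case too.

There are at least $k/2$ values of $j$ in (\ref{dprime}). Summing over them we obtain
$$
d'\leq12\sum_{j=0}^k\delta_j+\frac{8N}{k^2}\,\rank\sF .
$$
Together with (\ref{degF}) this gives the statement.
\end{proof}

\begin{thm}\label{spreadthm}
If $C$ is $(k,N)$-spread, then
$$
T_{3k}(C)\leq10512\,\frac{N^2}{k^2}+144\,k\,d^* .
$$
\end{thm}
\begin{proof}
The bundle $\Omega(2)$ is globally generated, hence so is $\sE_0(2kH)$. The inclusion $\sE_0\subset\sE$ is generically an equality. So every torsion free quotient of $\sE$ has slope at least $-2k\geq-2N/k^2$. By Proposition \ref{slope} we can apply Corollary \ref{bogomolov} with $\gamma=2N/k^2$, and by (\ref{rank}) we get
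$$
2\,\ch_2(\sE)\leq12\,M\,N^2/k^2 .
$$
Comparing with Lemma \ref{chern} and Proposition \ref{gain} and dividing by $M$, we find
$$
\frac{T_{3k}(C)}{864}\leq\frac{12N^2}{k^2}+\frac k6(d+d^*).
$$
Finally $kd\leq N^2/k^2$, because $d\leq N$ and $k^3\leq N$.
\end{proof}

\section{The inequality for arbitrary Legendrian curves}
\label{sez5}

\subsection{Reduction to spread curves}

\begin{proof}[Proof of Theorem \ref{C}]
We take $N=d$. If $C$ is not $(k,d)$-spread, we choose a polynomial which violates Definition \ref{spread} and we remove all the components which satisfy it. We repeat this, always with $N=d$, until the remaining curve is spread or empty.

Let $G$ be the product of the chosen polynomials and $(a,b)$ its type. By Theorem \ref{spreadthm} we can assume that at least one polynomial was chosen. Then $G$ is squarefree and it has no nonconstant factor in $\mC[x,y]$. The removed components have total degree at most $d$, so $ak^2+bd/k\leq d$. Hence
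\begin{equation}\label{ab}
a\leq d/k^2,\qquad b\leq k,\qquad ad+bd^*\leq R:=d^2/k^2+kd^*.
\end{equation}

Write $C=C_1\cup C_2\cup C_3$. Here $C_1$ is the union of the components which satisfy both $G$ and $G_z$, $C_2$ is the union of those which satisfy $G$ but not $G_z$, and $C_3$ is the union of the others. The curve $C_3$ is spread or empty.

We have $t_p\leq t_p(C_1\cup C_2)+t_p(C_3)$, and at each flag $\mu$ is the sum of the corresponding numbers for the three curves. By (\ref{flags}) it follows that
\begin{multline}\label{split}
T_{4k}(C)\leq T_{3k}(C_3)+T(C_1)+T(C_2)+|\Lambda_{C_1}\cap\Lambda_{C_2}|\\
+|\Lambda_{C_1\cup C_2}\cap\Lambda_{C_3}|+\sum_p\big(t_p(C_1\cup C_2)-k\big)^+ .
\end{multline}
The first term is bounded by Theorem \ref{spreadthm}. We estimate the others.

The resultant of $G$ and $G_z$ with respect to $z$ is a nonzero polynomial of degree at most $2ab$ which vanishes on $C_1$. So $d_1=\deg C_1\leq2d/k$. Intersecting $C_1$ with a general polar curve we get
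$$
T(C_1)\leq\sum_pm_p(C_1)(m_p(C_1)-1)\leq d_1^2\leq4d^2/k^2 .
$$

By Lemma \ref{solutions} and (\ref{ab}) we have $T(C_2)\leq R$.

The flags in the two intersections in (\ref{split}) lie over singular points of $C$, so they are points of $\mC^3$. Those of the first intersection give zeros of $G_z$ on the normalization of $C_2$, and those of the second give zeros of $G$ on the normalization of $C_3$. By (\ref{zeros}) each intersection has at most $R$ points.

If $t_p(C_1\cup C_2)>k$, the polynomial $G(p,z)$ has more than $b$ roots. So all the coefficients of $G$, as a polynomial in $z$, vanish at $p$. These coefficients have no common factor, hence a general linear combination of them vanishes on no component of $C$, and it has degree at most $a$. By B\'ezout's theorem the sum of the $m_p$ over these points is at most $ad$. So the last term of (\ref{split}) is at most $d^2/k^2$.

Adding up, $T_{4k}(C)\leq10520\,d^2/k^2+147\,kd^*$.
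\end{proof}

\subsection{Duality and the choice of $k$}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Lambda$ have bidegree $(d,d^*)$. By Remark \ref{structure} we can assume that $d\leq d^*$, and we can write $\Lambda$ as the union of $\Lambda_C$ and of the fibers over a finite set $P$. The curve $C$ has degree $d$ and class $d^*_C=d^*-|P|$. If $d=0$ then $b_1(\Lambda)=0$, so we assume $d\geq1$.

The fiber over $p$ meets $\Lambda_C$ in $t_p$ points. By Lemma \ref{euler},
\begin{equation}\label{chi}
-\chit(\Lambda)=T(C)+\sum_{p\in P}t_p+d_C^*-2d-2|P| .
\end{equation}
In particular $-\chit(\Lambda)\leq T_{4k}(C)+4k|P|+d^*$ for every $k\geq1$. The Betti numbers $b_0(\Lambda)$ and $b_2(\Lambda)$ are at most the number of irreducible components, which is at most $d+d^*$. Hence, if $k^3\leq d$, Theorem \ref{C} gives
$$
b_1(\Lambda)\leq11000\,\frac{d^2}{k^2}+154\,kd^*+2d+3d^* .
$$

Put $\kappa=(d^2/d^*)^{1/3}$ and $k=\max(1,\lfloor\kappa\rfloor)$. Since $1\leq d\leq d^*$ we have $k^3\leq d$. Moreover $\kappa/2\leq k\leq\kappa+1$, so
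$$
d^2/k^2\leq4(dd^*)^{2/3},\qquad kd^*\leq(dd^*)^{2/3}+d^* .
$$
This proves the bound on $b_1(\Lambda)$. The bound on $T(C)$ follows, since $T(C)\leq2d+b_1(\Lambda_C)$ by Lemma \ref{euler}.
\end{proof}

\begin{rmk}
Theorem \ref{C} fails in positive characteristic. The union of all the lines defined over a field with $q$ elements has $d\sim q^2$ and $d^*=0$, while $T_{4k}\sim q^3$ for $k=\lfloor q^{2/3}\rfloor$.
\end{rmk}

\section{Tangencies, incidences and cusps}
\label{sez6}

In this section $c$ denotes an absolute constant, not always the same.

\subsection{Tangencies}

\begin{proof}[Proof of Theorem \ref{B}]
Let $C$ be the union of the $n$ curves. It has degree $d\leq ne$ and class $d^*\leq ne^2$. At a flag with $\mathrm{mult}(\zeta)\geq2$ we have $\mathrm{mult}(\zeta)\leq2(\mu(\zeta)-1)$. By (\ref{flags}) the number of tangencies is at most $2T(C)$, and by Theorem \ref{A} this is at most $c\,e^2n^{4/3}$.

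For the optimality we start from a standard lattice example. Let $h=\lfloor(n/4)^{1/3}\rfloor$ and consider the $4h^3\leq n$ parabolas
$$
y=2(x-u)^2+v,\qquad y=-2(x-u')^2+v',
$$
with integers $1\leq u,u'\leq h$ and $1\leq v,v'\leq2h^2$. Two parabolas of different families are tangent at a point of $\mC^2$ exactly when $v'-v=(u-u')^2$, and this happens for at least $h^4$ pairs. A point of $\mC^2$ and a slope determine at most one parabola in each family, so these pairs give distinct flags.

Now apply a general projectivity and pull back by the map $[x_0:x_1:x_2]\mapsto[x_0^s:x_1^s:x_2^s]$, with $s=\lfloor e/2\rfloor$. Each conic is transversal to the coordinate triangle and misses its vertices. Hence its preimage is smooth, so irreducible, of degree $2s\leq e$. The map is \'etale of degree $s^2$ over the points of tangency. We obtain at least $s^2h^4$ tangencies, and adding further curves to reach the number $n$ does not destroy them.
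\end{proof}

\begin{rmk}
An irreducible curve of degree $e$ and geometric genus $g$ has class at most $2e+2g-2$. So the same proof bounds by $c\,(ne)^{4/3}$ the number of tangencies of $n$ curves whose degrees and geometric genera are all at most $e$.
\end{rmk}

\subsection{Incidences}

\begin{cor}\label{incidence}
Let $C$ be a reduced plane curve of degree $d$ and class $d^*$, and let $P$ be a set of $m$ points. Then
$$
\sum_{p\in P}m_p\leq c\,\big((dm)^{2/3}+(dd^*)^{2/3}+d+m\big).
$$
In particular $m$ points and $n$ distinct irreducible curves of degree at most $e$ have at most $c\,((mne)^{2/3}+e^2n^{4/3}+m)$ incidences.
\end{cor}
\begin{proof}
Let $\Lambda$ be the union of $\Lambda_C$ and of the fibers over $P$. It has bidegree $(d,d^*+m)$. By (\ref{chi}),
$$
\sum_{p\in P}m_p\leq T(C)+\sum_{p\in P}t_p\leq b_1(\Lambda)+2d+2m .
$$
We apply Theorem \ref{A}, and we note that $d^*\leq(dd^*)^{2/3}$ because $d^*\leq d^2$.
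\end{proof}

For example $n$ points and $n$ circles have $O(n^{4/3})$ incidences.

\subsection{Irreducible curves}
For an irreducible curve Theorem \ref{A} is a restriction on the Pl\"ucker characters.

\begin{cor}
Let $C$ be an irreducible plane curve of degree $d\geq2$ and class $d^*$. The geometric genus of $C$ and the number of its singular points which are not ordinary, in particular the number of its cusps, are at most $c\,(dd^*)^{2/3}$.
\end{cor}
\begin{proof}
The geometric genus is at most $b_1(\Lambda_C)/2$, and every singular point which is not ordinary contributes at least $1$ to $T(C)$. We have $d^*\leq d^2$ and, by biduality, $d\leq(d^*)^2$. Hence both $d$ and $d^*$ are at most $(dd^*)^{2/3}$, and we conclude by Theorem \ref{A}.
\end{proof}

\end{document}
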